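# All orders asymptotics of large partitions with any number of cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the complete asymptotic expansion of the sum over partitions with the Plancherel measure or its $q$-deformation. The Casimirs, the bounds on the numbers of rows and columns, and the number of cuts are arbitrary. The coefficients are the symplectic invariants of the spectral curve, the prefactor is explicit, and the remainder is exponentially small. The result holds for all parameters outside a closed set of measure zero. The proof also shows that discrete log-gases at $\beta=2$ are governed by the topological recursion.

## 1 Introduction: sums over partitions

A partition $\lambda=(\lambda_1\ge\lambda_2\ge\dots)$ has $|\lambda|$ boxes and $n(\lambda)$ rows. Its Plancherel weight is the product $\prod h^{-2}$ over its hook lengths. Eynard [E1] summed this weight, and its $q$-deformation, against an exponential of Casimirs. From a matrix integral he obtained
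$$\ln Z=\sum_g\hbar^{2g-2}F_g+\text{exponentially small},$$
where the $F_g$ are the symplectic invariants of [EO]. His derivation assumes that such an expansion exists, that there is one cut, and that the bound on $n(\lambda)$ is not felt. In the $q$-deformed case it is carried out for two Casimirs.

The formal side is now well understood, for $\mathbb P^1$ [NS, DOSS] and for toric threefolds [EO2, FLZ]. On the analytic side, [CMR] treats one family of multiplicative averages. The closest work is that of Borot, Gorin and Guionnet [BGG], following [BoGG]. For a large class of off-critical discrete ensembles they obtain the fluctuations and several terms of $\ln Z$. They leave open which recursion gives the higher orders, even at $\beta=2$.

Here we obtain **all orders, with any number of cuts, up to an exponentially small error**, for almost all parameters.

**Outline of the article:**

- Section 1 gives the definitions and the results.
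- Section 2 reduces $Z$ to sums with fixed filling fractions.
- Section 3 solves their loop equations and bounds the remainder.
- Section 4 computes the free energy.
- Section 5 shows that phase transitions are exceptional.
- Section 6 gives applications, and Section 7 concludes.

### 1.1 The measures and the Casimirs

For the Plancherel measure put $\chi(x)=x$ and $q=\hbar^{-2}$. For its deformation put $\chi(x)=2\sinh(x/2)$ and $q=e^{-\hbar}$. The Casimirs are defined by
$$\sum_k \frac{z^k}{k!}C_k(\lambda)=\sum_{i\ge1}e^{z(\lambda_i-i+1/2)}-\frac1z .$$
For real $t_1,\dots,t_d$ we study
$$Z=\sum_{n(\lambda)\le N,\ \lambda_1\le M}w(\lambda),\qquad w(\lambda)=\prod_{\text{hooks}}\chi(\hbar h)^{-2}\ \exp\Big(-\sum_{k=1}^d\frac{t_k}{k}\hbar^{k-1}C_k(\lambda)\Big).$$
Put $U(x)=\sum_k t_kx^{k+1}/(k(k+1))$, and call $\tau_-=-N\hbar$ and $\tau_+=M\hbar$ the *walls*. A wall may be infinite if $d=1$ or if $U''\to+\infty$ on that side. It is then replaced by any sufficiently distant finite wall (Lemma 2).

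We write $A\approx B$ for $A-B=O(e^{-c/\hbar})$. Constants are uniform on compact families of data. Let
$$Sf(x)=\frac1\hbar\int_{x-\hbar/2}^{x+\hbar/2}f,\qquad \Delta f(x)=f(x+\hbar)-2f(x)+f(x-\hbar)=\hbar^2S^2f''(x).$$
By $S^{-1}$ we mean the series $\frac{\hbar\partial/2}{\sinh(\hbar\partial/2)}$ stopped at order $c_0/\hbar$, with $c_0$ small. By Cauchy's estimates, $SS^{-1}f\approx f$ for analytic $f$.

### 1.2 Limit shape and spectral curve

A *profile* is a function $0\le\rho\le1$, equal to $1$ left of $\tau_-$ and to $0$ right of $\tau_+$, with $\int(\rho-1_{x<0})=0$. Put $m=-\rho'$. Let $L$ be the even $C^1$ function with $L(0)=0$ and $L''=\ln|\chi|$. The energy of a profile is
$$\mathcal E=\langle L(u-v),m\otimes m\rangle+\langle U,m\rangle .$$
Its quadratic part, $\mathcal Q(f)=-\iint\ln|\chi(u-v)|f(u)f(v)$ for $\int f=0$, has Fourier symbol $\pi/|k|$ or $\frac\pi k\coth\pi k$. Hence $\mathcal Q(f)\ge c\|f\|^2$, where $\|f\|$ is the $H^{-1/2}$ norm.

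So $\mathcal E$ is strictly convex, and it is weak-$*$ continuous. It has a unique minimiser $\bar\rho$, which depends continuously on the parameters. For a suitable constant $\ell$, the function $\varphi=U'+2L'*\bar m-\ell$ satisfies, between the walls,
$$\bar\rho=0\ \text{ where }\varphi>0,\qquad \bar\rho=1\ \text{ where }\varphi<0. \tag{1}$$
For $0<\operatorname{Im}x<\pi$ put
$$y(x)=\tfrac12U''(x)+\langle\ln\chi(x-\cdot),\bar m\rangle,\qquad P=\cosh y .$$
On the real axis $y=\varphi'/2+i\pi\bar\rho$. By Lemma 3, $P$ is holomorphic between the walls, and $\{0<\bar\rho<1\}$ consists of finitely many *cuts* $(a_j,b_j)$, $1\le j\le r$.

**Definition.** A zero of $\varphi$ in $[\tau_-,\tau_+]$ is *singular* if it is a wall or a multiple zero of $P^2-1$. The parameters $(t,\tau_\pm)$ are *regular* if there is no singular point. A wall is *active* if $\bar\rho$ jumps there.

For regular parameters choose small disjoint segments $I_j$ around the closed cuts, and put $I=\bigcup I_j$. The *filling fractions* of a profile equal to $\bar\rho$ outside $I$ are $\epsilon_j=\int_{I_j}x\,dm$. Those of $\bar\rho$ are denoted $\epsilon^*$.

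For $\epsilon$ near $\epsilon^*$, minimise $\mathcal E$ over these profiles at fixed $\epsilon$ (Lemma 4), and call the minimum $-F_0(\epsilon)$. The minimiser has its own cuts and its own $y$. Its *spectral curve* is the double cover of the $X$-sphere branched at the ends of the cuts, where $X=x$, or $X=e^x$ in the deformed case.

Let $\omega_{0,2}=B$ be the Bergman kernel with zero periods around the cuts, and let $z\mapsto\bar z$ exchange the sheets. Following [EO], set
$$\omega_{g,n+1}(z_0,\mathbf z)=\sum_a\operatorname*{Res}_{z=a}\frac{\int_{\bar z}^zB(z_0,\cdot)}{2(y(z)-y(\bar z))\,dx(z)}\Big[\omega_{g-1,n+2}(z,\bar z,\mathbf z)+{\sum}'\omega_{h}(z,\mathbf z')\,\omega_{g-h}(\bar z,\mathbf z'')\Big]. \tag{2}$$
Here $a$ runs over the branch points, and $\sum'$ runs over $h$ and $\mathbf z=\mathbf z'\sqcup\mathbf z''$, omitting $\omega_{0,1}=y\,dx$. For $g\ge2$,
$$F_g=\frac{\mathcal D\omega_{g,1}}{2-2g},\qquad \mathcal D\omega=\sum_a\operatorname*{Res}_a\Phi\,\omega,\qquad \Phi=\int_a(y-y(a))\,dx .$$
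The term $F_1$ is given by (16).

### 1.3 Results

With $B_k$ the Bernoulli numbers, put
$$\zeta_\hbar=\tfrac1{12}\ln\hbar+\zeta'(-1),\qquad \kappa_\hbar=-\sum_{2\le g\le c_0/\hbar}\frac{B_{2g}B_{2g-2}\,\hbar^{2g-2}}{2g(2g-2)(2g-2)!}$$
in the deformed case. For the Plancherel measure keep $\zeta_\hbar$ and put $\kappa_\hbar=0$.

**Theorem 1.** *Let the parameters be regular, with $r$ cuts and no active wall. For all small enough $a,\delta>0$ there is $c>0$ such that, as $\hbar\to0$, locally uniformly in the parameters,*
$$\boxed{\,Z=e^{(r-1)\zeta_\hbar+\kappa_\hbar}\sum_{\epsilon}\exp\Big(\sum_{0\le g\le a/\hbar}\hbar^{2g-2}F_g(\epsilon)\Big)\,\big(1+O(e^{-c/\hbar})\big).}\tag{3}$$
*The sum is over $\epsilon\in\hbar\mathbb Z^r$ with $\sum\epsilon_j=\sum\epsilon_j^*$ and $|\epsilon-\epsilon^*|<\delta$.*

*With active walls, (3) holds after the following changes.*

- *Each active wall $\tau$ adds $2(S^{-1}-1)L(x-\tau)$ to $U$ on $I$.*
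- *Each contributes the factor $\exp\big(\zeta_\hbar-\kappa_\hbar-\hbar^{-2}(S^{-1}-1)U(\tau)\big)$.*
- *If both are active, there is a further factor $\exp\big(-2\hbar^{-2}(S^{-2}-1)L(\tau_+-\tau_-)\big)$.*

**Theorem 2.** *The non-regular parameters form a closed set of Lebesgue measure zero. Among the translates $(U(x+\alpha),\tau_\pm-\alpha)$ of any parameters, at most countably many are non-regular.*

The form of (3) is the one predicted for matrix integrals in [BDE, E2]. Section 6.1 shows that the order of the remainder is optimal and that regularity cannot be dropped.

## 2 Transformation into a gas of corners

### 2.1 The weight of a partition

We use the description of Nekrasov and Okounkov [NO]. Cut $\mathbb R$ into cells at the points of $\hbar\mathbb Z$, and put particles in the cells centred at $\hbar(\lambda_i-i+\frac12)$. The indicator $\rho$ of the occupied cells is a profile. The measure $m$ has alternating masses $\pm1$ at the corners of $\lambda$.

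Let $\Gamma$ be the even function on $\hbar\mathbb Z$ with $\Gamma(0)=0$, $\Delta\Gamma(0)=\ln(\hbar/2\pi)$, and $\Delta\Gamma=\ln|\chi|$ elsewhere. Hooks correspond to pairs formed by a hole and a particle on its right. Summation by parts gives, with $\tilde m=S^{-1}m$,
$$\ln w=-\langle\Gamma(u-v),m\otimes m\rangle-\hbar^{-2}\langle U,\tilde m\rangle. \tag{4}$$
Write $\Gamma_0,L_0$ for the case $\chi(x)=x$. In terms of the Barnes function,
$$\Gamma_0(\hbar n)=\ln G(|n|+1)+\tfrac{n^2}2\ln\hbar-\tfrac{|n|}2\ln2\pi .$$
For bounded $x$,
$$\Gamma_0\approx\hbar^{-2}S^{-2}L_0+\zeta_\hbar\quad(|x|\ge c),\qquad \Gamma-\Gamma_0\approx\hbar^{-2}S^{-2}(L-L_0)-\kappa_\hbar. \tag{5}$$
The first relation is Barnes' expansion with its factorial remainder bound [Nem]. In the second, both sides are even, and they have the same value at $0$ and the same second differences, up to $\approx$.

### 2.2 Fixed filling fractions

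Take disjoint segments $I_j$, and prescribe a value $0$ or $1$ for $\rho$ on each side of each. This fixes the mass $e_j\in\{0,\pm1\}$ of $m_j=m|_{I_j}$. Fix also $\epsilon_j=\int x\,dm_j\in\hbar\mathbb Z$.

A *local sum* $Z_{\rm loc}$ runs over all fillings of the cells of $I$ with these data, with weight
$$\ln w_{\rm loc}=-\sum_j\langle\Gamma_0(u-v),m_j\otimes m_j\rangle-\hbar^{-2}\langle R,\tilde m\otimes\tilde m\rangle-\hbar^{-2}\langle W,\tilde m\rangle .$$
Here $R(u,v)=R(v,u)$ and $W$ are any real-analytic functions on $I^2$ and $I$. The corresponding energy is
$$\mathcal E=\sum_j\langle L_0,m_j\otimes m_j\rangle+\langle R,m\otimes m\rangle+\langle W,m\rangle .$$
For $x$ near $I_j$ put
$$y[m](x)=\langle\ln(x-\cdot),m_j\rangle+\langle\partial_x^2R(x,\cdot),m\rangle+\tfrac12W''(x).$$
The local sum is *regular* if it satisfies two conditions.

- **(R1)** The quadratic part of $\mathcal E$ satisfies $\mathcal Q(f)\ge c\|f\|^2$ when $f$ has integral zero on each $I_j$.
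- **(R2)** There is a continuous $\bar\rho$ with the given data, lying in $(0,1)$ on one interval $(a_j,b_j)$ strictly inside each $I_j$, and constant on both sides of it. For $y=y[\bar m]$, the functions $\cosh y$ and $H=\sinh y/\sqrt{(x-a_j)(x-b_j)}$ are holomorphic near $I_j$, and $H\ne0$ on $I_j$.

Under (R2), $\operatorname{Re}y$ vanishes exactly on the closed cuts. Let $\varphi$ be the primitive of $2\operatorname{Re}y$ which vanishes there. The square-root behaviour of $y$ at the ends gives (1), so $\bar\rho$ minimises $\mathcal E$.

Now return to $Z$, and let $\Lambda$ be the set of active walls. A partition which agrees with $\bar\rho$ outside $I$ has $m=\sum m_j+\sum_{\tau\in\Lambda}\delta_\tau$. Choose
$$R=L(u-v)-\delta_{jj'}L_0(u-v)\ \text{ on }I_j\times I_{j'},\qquad W=U+2\sum_{\tau\in\Lambda}S^{-1}L(x-\tau). \tag{6}$$
The total mass of $m$ is $1$, so (4) and (5) give
$$\ln w\approx\ln w_{\rm loc}+\Big(\sum e_j^2+|\Lambda|-1\Big)\zeta_\hbar+(1-|\Lambda|)\kappa_\hbar-\hbar^{-2}\Big(\sum_{\tau}S^{-1}U(\tau)+\sum_{\tau\ne\tau'}S^{-2}L(\tau-\tau')\Big), \tag{7}$$
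where $\tau,\tau'$ run over $\Lambda$.

### 2.3 Frozen regions

**Lemma 1.** *Consider $Z$ with finite walls, or a regular local sum.*

*(i) $\|\rho-\bar\rho\|\le\hbar^{1/3}$ except with probability $O(e^{-c\hbar^{-4/3}})$, and $\hbar^2\ln Z\to-\min\mathcal E$.*

*(ii) On a compact set where $\varphi\neq0$, we have $\rho=\bar\rho$ except with probability $O(e^{-c/\hbar})$.*

*Proof.* The second difference of $\Gamma-\hbar^{-2}L$ at $\hbar n$ is $O((1+n^2)^{-1})$. Hence $\ln w+\hbar^{-2}\mathcal E$ is $O(1/\hbar)$, and it changes by $O(1)$ when one particle is moved. With $f=\rho-\bar\rho$, (1) gives
$$\mathcal E(\rho)-\mathcal E(\bar\rho)=\int\varphi f+\mathcal Q(f)\ge c\|f\|^2 .$$
Rounding a primitive of $\bar\rho$ at the lattice points gives a configuration with $f=F'$ and $F=O(\hbar)$. Its excess energy is $O(\hbar)$, because $\varphi'\in L^2$ and $\mathcal Q(f)\le C\|f\|_2\|F\|_2$. There are $e^{O(1/\hbar)}$ configurations, and (i) follows.

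For (ii) we use a cut. For $Z$, one exists by Lemma 3, whose proof uses only (i). On the event in (i), each cut contains particles and holes, and the first variation of $\mathcal E$ at $\rho$ is uniformly close to that at $\bar\rho$. Suppose a particle sits where $\varphi\ge c$. Move it to a hole in a cut, staying in the same $I_j$ for a local sum. This multiplies the weight by at least $e^{c/2\hbar}$, and the map is at most $O(\hbar^{-2})$ to one. Holes are treated in the same way. ∎

**Lemma 2.** *If $U''$ is bounded below on $(\tau_-,\infty)$, there is $T$, independent of $M\le\infty$, such that $\hbar\lambda_1>T$ has probability $O(e^{-1/\hbar})$. The symmetric statement holds for $n(\lambda)$.*

*Proof.* A box of content $k$ carries the factor $e^{-SU''(\hbar k)}\le C$, and $\chi(x)\ge x$ for $x>0$. So the partitions of $n$ have total weight at most $w(\emptyset)(C/\hbar^2)^n/n!$. We may therefore assume $|\lambda|\le C/\hbar^2$, and then the first positive hole $u$ is bounded.

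Move the rightmost particle from $v$ to $u$, obtaining $\lambda^*$. The Frobenius form of the hook product gives
$$\frac{w(\lambda)}{w(\lambda^*)}=\frac{\psi(v)^2}{\psi(u)^2}\,e^{(U'(u)-U'(v))/\hbar},\qquad \psi(x)=\frac{\prod_p|\chi(x-p)|}{\prod_b\chi(x-b)\prod_{0<k<x/\hbar}\chi(\hbar k)} .$$
Here $p$ runs over the other positive particles and $b$ over the negative holes. There is one more $b$ than $p$, so pairing them gives $\psi(v)\le e^{-(v\ln v-Cv)/\hbar}$. The $p$ are distinct lattice points and $\sum_b(u-b)\le C/\hbar$, so $\psi(u)\ge e^{-C/\hbar}$. For fixed $v$ the map is $O(1/\hbar)$ to one. Sum over $v>T$. ∎

By Lemma 1(i), $\bar\rho$ does not depend on the position of a wall beyond $T$. Since $\varphi'\to+\infty$, a distant wall is neither singular nor active. This justifies our treatment of infinite walls.

### 2.4 Adding a box

The following pole cancellation is Nekrasov's equation [N, BoGG]. For $Z$ put
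$$Y(x)=e^{SU''(x)/2}\prod_u\chi(x-u)^{m(\{u\})}.$$
For a local sum, near $I_j$, put
$$Y(x)=\prod_{u\in I_j}(x-u)^{m(\{u\})}\ \exp\Big(\hbar^{-2}\Delta S^{-1}\big(\langle R(x,\cdot),\tilde m\rangle+\tfrac12W(x)\big)\Big).$$
Adding a box at a corner $u$ of mass $+1$ produces $m^+=m+\Delta\delta_u$. Then $Y$ has a simple zero at $u$, and $Y^+$ has a simple pole. Their product is negative there. Since $\ln w$ is quadratic in $m$, we get $w/w^+=-(YY^+)(u)$, that is,
$$w^+\operatorname*{Res}_uY^++w\operatorname*{Res}_uY^{-1}=0. \tag{8}$$

**Lemma 3.** *The function $(x-\tau_-)(x-\tau_+)P$ extends to a real holomorphic function on $|\operatorname{Im}x|<\pi$, continuously in the parameters. The cuts are the components of $\{x\in\mathbb R:|P|<1\}$, and $1\le r<\infty$. For regular parameters, the closed cuts are disjoint and form the zero set of $\varphi$ in $[\tau_-,\tau_+]$.*

*Proof.* Round the walls to the lattice. By (8), the poles of $\mathbb E(Y+Y^{-1})$ cancel except at the walls. By Lemma 1(i), this function tends to $2P$ on contours surrounding $[\tau_-,\tau_+]$. The maximum principle gives the extension and its continuity.

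Since $e^y=P\pm\sqrt{P^2-1}$, the function $y$ is continuous up to the real axis away from the poles of $P$. So $\bar\rho=0$ where $P\ge1$, $\bar\rho=1$ where $P\le-1$, and $\cos\pi\bar\rho=P$ elsewhere. The mass constraint prevents $\bar\rho$ from being identically $0$ or $1$ between the walls, so there is a cut. There are finitely many because $P$ is meromorphic and not constant.

An interior zero of $\varphi$ outside the closed cuts is a local extremum, by (1). Thus $P^2-1$ vanishes there without changing sign. The same happens at a common end of two cuts. Both kinds of point are singular. ∎

So for regular parameters, the data (6), with $S^{-1}$ replaced by $1$ and $\epsilon=\epsilon^*$, satisfy (R1) and (R2). The local and global functions $y$ differ by constants in $i\pi\mathbb Z$.

## 3 Loop equations and topological recursion

In this section we fix a regular local sum.

### 3.1 Zhukovsky modes

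Near the $j$-th cut write $x=x_j+\gamma_j(z+1/z)$, the cut being $|z|=1$. Choose $\sigma_2>1$ so that $R$, $W$, $\cosh y$ and $H^{\pm1}$ are holomorphic on the closed ellipses bounded by $|z|=\sigma_2$. By Lemma 1(ii) we may shrink $I_j$ until it lies strictly inside an ellipse $|z|=\sigma_1<\sigma_2$. Contours are $|z|=\sigma$ with $\sigma_1<\sigma<\sigma_2$. We identify forms with functions by dividing by $dx$.

We use indices $\mu=(j,k)$ and $\nu=(j',l)$ with $k,l\ge1$. Let
$$T_\mu=\frac{z^k+z^{-k}}{\sqrt k},\qquad V_\mu=\frac{z^k-z^{-k}}{\sqrt k}$$
near the $j$-th cut, and $0$ near the others. Up to terms locally constant in $u$ or in $v$, expand
$$\partial_u\partial_vR=\sum\mathsf R_{\mu\nu}T_\mu(u)T_\nu(v),\qquad\text{and put}\quad\mathsf A=1+2\mathsf R .$$
Let $f$ be supported on the cuts, with integral zero on each, and put $\beta_\mu=\int T_\mu f$. The Chebyshev expansion of the logarithm gives $\mathcal Q(f)=\frac12\beta\cdot\mathsf A\beta$ and $|\beta|\le C\|f\|$. Thus $\mathsf A\ge c$ by (R1). Both $\mathsf R$ and $\mathsf A^{-1}-1=-2\mathsf R+4\mathsf R\mathsf A^{-1}\mathsf R$ have entries $O(\sigma_2^{-k-l})$.

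Our random variables are $\mathsf y=y[\tilde m]$ and $\beta_\mu=\langle\int T_\mu\,dx,\ \tilde m-\bar m\rangle$. The same expansion shows that $\eta=\mathsf y-y$ equals
$$\eta[\beta]=\tfrac12\sum_\mu\big((\mathsf A\beta)_\mu\,dT_\mu-\beta_\mu\,dV_\mu\big),\qquad\text{whence}\qquad \frac1{2\pi i}\oint V_\mu\,\eta[\beta]=-(\mathsf A\beta)_\mu. \tag{9}$$

**Lemma 4.** *Regularity persists under small changes of $\epsilon$ and $W$, and $y$ depends analytically on them.*

*Proof.* Let $\mathcal W$ be the algebra of Laurent series converging absolutely on the circles $|z|=\sigma$. Let $\mathcal W_+$ consist of those which extend holomorphically inside the ellipses. Add multiples of $\delta'_{x_j}$ to $\bar m$ to get a distribution $m_\epsilon$ with the new filling fractions. We look for $\hat y=y[m_\epsilon]+\eta[\beta]$ with $\cosh\hat y\in\mathcal W_+$.

The linearised map is
$$\beta\mapsto\eta[\beta]\sinh y\equiv-H\sum_k\sqrt k\,(\mathsf A\beta)_{jk}\,z^{-k}\pmod{\mathcal W_+}.$$
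It is an isomorphism onto $\mathcal W/\mathcal W_+$ for the norm $\sum\sqrt k\,\sigma^{-k}|\beta_\mu|$. The implicit function theorem therefore gives a real solution.

In each ellipse $\cosh^2\hat y-1$ still has exactly two zeros, simple and real. So $\hat y$ continues up to the segment joining them, and its jump defines a profile of the shape required in (R2). If $m$ is the measure of this profile, $\hat y-y[m]$ is holomorphic in the ellipses. By Liouville's theorem the exterior Cauchy parts of $\hat y$ and $y[m]$ agree. So $m$ has the moments encoded by $\epsilon$ and $\beta$, and $\hat y=y[m]$. ∎

### 3.2 Correlation functions

Define
$$\mathsf B=\frac{\delta_{jj'}}2\Big(\frac{dz\,dz'}{(z-z')^2}+\frac{dz\,dz'}{(zz'-1)^2}\Big)+\frac14\sum(\mathsf A^{-1}-1)_{\mu\nu}\,dV_\mu(z)\,dV_\nu(z'),$$
$$\Pi=\frac{\delta_{jj'}}{(x-x')^2}-\partial_x^2\partial_{x'}^2R,\qquad \mathsf C=\mathsf B-\tfrac12\Pi .$$
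The kernel $\mathsf B$ is odd under $z\mapsto1/z$. Summing geometric series gives
$$\mathsf C=(\eta\otimes\eta)[\mathsf A^{-1}],\qquad \mathsf B(\cdot,z')=\eta\big[-\tfrac12\mathsf A^{-1}dV(z')\big]\quad\text{for }|z'|\text{ near }1. \tag{10}$$
We define $\omega_{g,n}$ and $F_g$ for a local sum by (2), with $B=\mathsf B+\frac12\delta_{jj'}(x-x')^{-2}$.

For the data (6) this agrees with Section 1.2. Indeed, $\eta[\beta]$ then has the form $-\int(\ln\chi)'(x-u)f(u)\,du\,dx$, where $f$ is the analytic functional with modes $\beta$. This form is holomorphic on the $X$-sphere outside the ellipses and has zero periods. By (10) and oddness, $\mathsf B$ continues to the compact curve as the odd part of the Bergman kernel. The two even parts differ by a holomorphic function of $(x,x')$, which gives no residue in (2).

We use the following standard properties of (2) [EO, BEO, BS], valid for $2g-2+n>0$.

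- The form $\omega_{g,n}$ is symmetric, odd in each variable, and has poles only at branch points.
- In each variable, $\omega(z_0)=\sum_a\operatorname{Res}_{z=a}\omega(z)\int_a^z\mathsf B(z_0,\cdot)$ (projection property).
- The bracket in (2), with the $\omega_{0,1}$ terms restored, is $dx^2$ times a function holomorphic at the branch points (quadratic loop equation).
- $\mathcal D\omega_{g,n+1}=(2-2g-n)\,\omega_{g,n}$ (dilaton equation).

**Proposition 1.** *To all orders, locally uniformly on $\sigma_1<|z_i|<\sigma_2$, the cumulants of $\mathsf y$ are*
$$\langle\mathsf y(x_1)\cdots\mathsf y(x_n)\rangle_c\sim\sum_{g\ge0}\hbar^{2g-2+2n}\omega_{g,n}, \tag{11}$$
*where $\omega_{0,2}$ is to be read as $\mathsf C$.*

We first write the loop equation. Let $X_i=\langle\phi_i,\tilde m-\bar m\rangle$, and let $F$ and the $\phi_i$ be holomorphic near the closed ellipses bounded by $|z|=\sigma$. Then, with suprema taken there,
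$$\oint F\sum_\pm\mathbb E\Big[e^{\pm S\mathsf y}\prod_i\big(X_i\mp\tfrac{\hbar^2}2S\phi_i''\big)\Big]dx=O(e^{-c/\hbar})\,\sup|F|\prod_i\big(C\sup|\phi_i''|\big). \tag{12}$$
To see this, replace $e^{S\mathsf y}$ by $Y\approx e^{S\mathsf y}$ and take residues. The residues of $Y^{\pm1}$ are bounded, because zeros and poles interlace. Adding a box at $u$ increases $X_i$ by $\Delta S^{-1}\phi_i(u)\approx\hbar^2S\phi_i''(u)$, so the residues cancel in pairs by (8). Only corners at the ends of $I_j$ are unpaired, and they are exponentially unlikely by Lemma 1(ii).

The choice $\phi_i''=-\Pi(\cdot,x_i)$, with $x_i$ outside the contour, gives $X_i=\eta(x_i)$.

**Lemma 5.** *For this choice, the formal expectation with cumulants (11) makes the left side of (12) vanish at every order in $\hbar$.*

That the quadratic loop equation implies higher ones is an idea of [DKPS]. We give a direct proof, using the level-two null vector at central charge $1$.

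*Proof.* Work near a branch point $a$ and put $J=(\mathsf y-y(a))/\hbar$. For polynomials $A_i$ in $J$ and its derivatives, define $\langle A_1(x_1)\cdots A_n(x_n)\rangle$ by the moment–cumulant formula and (11), with one change. For $\omega_{0,2}$, use $\mathsf B$ between different $A_i$, and $\mathsf B-\frac12(x-x')^{-2}$ within one $A_i$.

If $A$ is even, $\langle A(x)J(x_1)\cdots J(x_n)\rangle$ is invariant under $z\mapsto1/z$, so it is meromorphic in $x$. Call $A$ *good* if all these functions are holomorphic at $a$. By merging points, they then remain so with polynomial insertions. Good polynomials form a vector space stable under $\partial$. It contains $1$, and it contains $J^2$ by the quadratic loop equation.

Wick's formula reads
$$J^2(x')\cdot A(x)=\big(J(x')^2+2J(x')\,\mathsf d+\mathsf d^2\big)A .$$
Here $\mathsf d$ is the derivation with $\mathsf dJ(x)=\frac12(x'-x)^{-2}$, and $J(x')$ on the right is Taylor expanded at $x$. Let $L_{-n}A$ be the coefficient of $(x'-x)^{n-2}$.

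If $A$ is good, so is $L_{-n}A$. Indeed, this coefficient is a contour integral around $x'=x$. Since $J^2$ is good, the contour can be enlarged to a fixed circle around $a$. On that circle the integrand is holomorphic in $x$.

Now take $A=\cosh\int_x^{x+u}J=\sum_kA_ku^k$. We have $\mathsf d\int_x^{x+u}J=\frac12\big(\frac1{x'-x-u}-\frac1{x'-x}\big)$. Divide Wick's formula by $x'-x-u$ and integrate around $x$ and $x+u$. This gives
$$\sum_{n\ge2}u^{n-2}L_{-n}A=J(x+u)^2A+\Big(J'(x+u)-\frac{J(x+u)-J(x)}u\Big)\sinh\!\int_x^{x+u}\!\!J=\partial_u^2A-\frac{\partial_xA}u .$$
Therefore
$$k(k-1)A_k=\partial A_{k-1}+\sum_{n=2}^kL_{-n}A_{k-n},\qquad A_0=1,\quad A_1=0,$$
and every $A_k$ is good. Put $u=\hbar v$. At each order in $\hbar$ the correlators of $A$ are entire in $v$, so we may set $v=1$. After a shift by $\hbar/2$, and since $y(a)\in i\pi\mathbb Z$, we find that $\cosh S\mathsf y$ is good.

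It remains to compare the two contraction rules. Since $\mathsf B=\mathsf C+\frac12\Pi$, contracting $e^{\pm S\mathsf y}$ with the insertions produces exactly the shifts in (12). Contractions among the insertions do not depend on $x$. The self-contractions differ by $\frac12\partial_x^2\partial_{x'}^2R$, which multiplies both exponentials by the same holomorphic factor. So the integrand of (12) is single-valued across the cut and holomorphic at both ends. ∎

*Proof of Proposition 1.* We use a bootstrap, as in [BG, BGG]. Let $D_n$ be the difference between the true and the formal $n$-th moments of $\eta$, the latter truncated at a high order. We prove $D_n=O(\hbar^{(n+p)/3})$ for all $n$, by induction on $p$. The case $p=0$ follows from Lemma 1(i), since $\eta$ is bounded and the formal moment is $O(\hbar^n)$.

Subtract the formal equation from (12) and Taylor expand the exponentials in $\eta$ to a high order. The terms with $\cosh y$ and no further dependence on $x$ integrate to zero. The main term is $2\sinh y\,D_{n+1}$. Every other term contains either $D_{n+l}$ with $l\ge2$, or $\hbar^{2i}D_l$ with $i\ge1$ and $l\ge n-i$. Hence
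$$\oint F\sinh y\ D_{n+1}(x,x_1,\dots,x_n)\,dx=O(\hbar^{(n+2+p)/3})\sup|F| .$$
By (10) and the projection property, $D_{n+1}$ has the form $\eta[\beta]$ in its first variable. Take $F=V_\mu/\sinh y$, which is holomorphic in the ellipse. Then (9) gives $\beta_\mu=O(\sigma^k\hbar^{(n+2+p)/3})$. Since $\sigma>\sigma_1$ is arbitrary, the induction is complete. ∎

### 3.3 Size of the remainder

Factorial bounds on the coefficients are proved in [BEG]. We also need to bound the distance between the series and the actual sum.

**Proposition 2.** *Let $\mathcal O=\sum o_\mu\beta_\mu+\sum o_{\mu\nu}\beta_\mu\beta_\nu$, with $o_\mu=O(\sigma_2^{-k})$ and $o_{\mu\nu}=O(\sigma_2^{-k-l})$. Let $\sum f_n\hbar^n$ be the expansion of $\mathbb E\,\mathcal O$ given by Proposition 1. Then $|f_n|\le C^{n+1}n!$, and $\mathbb E\,\mathcal O\approx\sum_{n\le a/\hbar}f_n\hbar^n$ for every small $a>0$.*

*Proof.* We truncate the loop equations at degree $D$, and show that they become a contraction for complex $\hbar$ of size $1/D$.

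*Norms.* Treat $\beta_\mu$ as an indeterminate of degree $k$. Fix a small $\theta>0$ and put
$$v_k=(1+|k|)^{-2}+D(D+|k|)^{-2},\qquad \|\beta_\mu\|=\theta\,\sigma^kv_k/\sqrt k .$$
Extend the norm multiplicatively to monomials, and as an $\ell^1$ norm to series. Uniformly in $D$, we have $\sum_kv_k\le C$, and $v_l\le4v_k$ for $|l|\ge|k|/2$. Hence $v*v\le Cv$.

For $G=\sum_{l\in\mathbb Z}G_lz^{-l}$, the norm $|G|_*=\sup_l\sigma^{-l}\|G_l\|/v_l$ is therefore submultiplicative up to a constant. Functions holomorphic and bounded on a fixed annulus around $|z|=\sigma$ have bounded norm. Since $v_k$ decreases for $k\ge0$,
$$\Big\|\oint V_\mu\,z^{l}\,G\,dx\Big\|\le\frac C\theta\,\sigma^{l}\,\|\beta_\mu\|\,|G|_*\qquad(l\ge0). \tag{13}$$

*The contraction.* Let $\hbar\in\mathbb C$ with $D|\hbar|\le\theta^2$, and set the variables of degree $>D$ to zero. In this step $C$ is independent of $\theta$ and $D$.

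By (9), $\eta=\sum\sqrt k\,\beta_\mu z^{-k}g_\mu$, with the $g_\mu$ uniformly bounded on a fixed annulus. Applying $S$ changes $g_\mu$ by $O(D|\hbar|)$. So $|\eta|_*\le C\theta$, and
$$\big|e^{\pm S\mathsf y}-e^{\pm y}(1\pm\eta)\big|_*\le C\theta^2. \tag{14}$$
The shift of $\beta_\nu$ in (12) is $\frac{\hbar^2}2ST'_\nu$. It equals $\hbar^2\sqrt l\,z^l$ times a uniformly bounded function. For $l\le D$ we have $v_l\ge1/(4D)$, so
$$|\hbar|^2\sqrt l\,\sigma^l\le4|\hbar|^2\,l\,D\,\|\beta_\nu\|/\theta .$$
For a monomial $\Psi$ of degree at most $D$, define $N_\mu$ by
$$\frac1{2\pi i}\oint\frac{V_\mu}{2\sinh y}\sum_\pm e^{\pm S\mathsf y}\,\Psi\big(\beta\mp\tfrac{\hbar^2}2ST'\big)\,dx=-(\mathsf A\beta)_\mu\Psi+N_\mu .$$
Use (13) and (14) for the terms without a shift, and (13) for those with at least one. We get
$$\|N_\mu\|\le\frac C\theta\Big(\theta^2+e^{C|\hbar|^2D^2/\theta}-1\Big)\|\beta_\mu\|\,\|\Psi\|\le C\theta\,\|\beta_\mu\|\,\|\Psi\|. \tag{15}$$
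The same bound holds for $(\mathsf A^{-1}N)_\mu$, by the decay of $\mathsf A^{-1}-1$.

Write each non-constant monomial of degree at most $D$ as $\beta_\mu\Psi$, by a fixed rule. Let $\mathcal T_D(\beta_\mu\Psi)$ be the part of $(\mathsf A^{-1}N)_\mu$ of degree at most $D$. We fix $\theta$ so that $\|\mathcal T_D\|\le\frac12$. There is then a unique linear form $E_D$ on polynomials of degree at most $D$ with $E_D1=1$ and $E_D=E_D\mathcal T_D$ on non-constant monomials. It has norm $1$ and is holomorphic for $|\hbar|\le\theta^2/D$.

*Dependence on $D$.* The form $E_D$ does not depend on $\sigma$. Using a slightly smaller $\sigma$ gives $|E_{D+1}\Psi|\le e^{-c\deg\Psi}\|\Psi\|$ for monomials. Since $\mathcal T_D$ is the truncation of $\mathcal T_{D+1}$, the form $E_{D+1}$ solves the equations of $E_D$ up to $O(e^{-cD})$. The contraction gives $\|E_{D+1}-E_D\|\le Ce^{-cD}$.

Let $f_D(\hbar)=\sum f_{D,n}\hbar^n$ be the value of $E_D$ on the part of $\mathcal O$ of degree at most $D$. The functions $f_D$ are uniformly bounded, and Cauchy's estimate gives
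$$|f_{D+1,n}-f_{D,n}|\le Ce^{-cD}\big((D+1)/\theta^2\big)^n .$$
So $f_{D,n}$ has a limit $\hat f_n$, with $|\hat f_n|\le C^{n+1}n!$.

*Comparison with the sum.* Take $\hbar>0$ and $D=\lfloor b/\hbar\rfloor$, with $b\le\theta^2/2$ small. Condition on the event of Lemma 1(i). There $|\beta_\mu|\le C\hbar^{1/3}\sigma_1^k\le e^{-ck}\|\beta_\mu\|$ for small $\hbar$. The terms discarded in defining $\mathcal T_D$ thus have relative size $O(e^{-cD})$. The error in (12), including the effect of conditioning, has relative size $C^De^{-c/\hbar}$, which is exponentially small when $b$ is small. The contraction now gives $\mathbb E\,\mathcal O\approx f_D(\hbar)$.

Let $K=\lfloor a/\hbar\rfloor$, with $a$ much smaller than $b$. The Taylor remainder of $f_D$ at order $K$ is $O(2^{-K})$. Moreover
$$\sum_{n\le K}|\hat f_n-f_{D,n}|\,\hbar^n\le C(K+1)\sum_{D'\ge D}e^{-cD'}\Big(\frac{D'+1}D\Big)^K\approx0 .$$
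This proves the statement with $\hat f_n$ in place of $f_n$. The same data $R,W,\epsilon$ define local sums with mesh $\hbar/2,\hbar/3,\dots$, and both expansions hold along this sequence. Hence $\hat f_n=f_n$. ∎

## 4 The free energy

For a regular local sum put $F_0=-\min\mathcal E$ and
$$F_1=-\frac12\ln\det\mathsf A-\frac1{24}\sum_j\ln\Big|\gamma_j^2\,\frac{dy}{dz}(1)\,\frac{dy}{dz}(-1)\Big|. \tag{16}$$

**Proposition 3.** *Let $r_0$ be the number of $j$ with $e_j=0$. For small $a>0$,*
$$\ln Z_{\rm loc}\approx r_0\,\zeta_\hbar+\sum_{g\le a/\hbar}\hbar^{2g-2}F_g .$$

We decouple the cuts by interpolation, a method used in [Sh, BG, BGG], and deform each cut to a solvable model.

### 4.1 Two deformations

Both deformations have a parameter $s\in[0,1]$ and preserve $e_j$ and $\epsilon_j$.

**(a)** Take $R_s=sR$ and $W_s=W+2(1-s)\langle R,\bar m\rangle$. The function $y$ does not change, and (R1) holds by convexity. At $s=0$ the sum factorises over the cuts.

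**(b)** For one cut and $R=0$, condition (R2) gives
$$y=e\ln z+\sum_{k\ge1}c_k(z^k-z^{-k}),\qquad W''=-2e\ln\gamma+2\sum_kc_k(z^k+z^{-k}),\qquad \epsilon=ex_1+2\gamma c_1. \tag{17}$$
Conversely, take real, exponentially decreasing $c_k$. They define a regular sum on a small enough segment, provided that $0<\bar\rho<1$ on the cut and $dy\ne0$ at $z=\pm1$. For given end values of $\bar\rho$, these conditions are convex in $y$.

If $e\ne0$, interpolate $y$ linearly to $e\ln z$, and adjust the centre $x_1$ to keep $\epsilon$ fixed. If $e=0$, interpolate to $c_1(z-1/z)$ with $c_1$ small and of the sign of $\epsilon$, and adjust $\gamma$. By Lemma 1(ii) the segment $I$ may be changed finitely many times along the way.

**Lemma 6.** *Along (a) and (b), $\ln Z_{\rm loc}-\sum_{g\le a/\hbar}\hbar^{2g-2}F_g$ is constant up to $O(e^{-c/\hbar})$.*

*Proof.* A dot denotes $\partial_s$ at fixed $x$. Since $\bar m$ is the minimiser,
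$$\hbar^2\partial_s\ln Z_{\rm loc}=\dot F_0+\mathbb E\,\mathcal O,\qquad \mathcal O=-\big\langle\dot W+2\langle\dot R,\bar m\rangle,\ \tilde m-\bar m\big\rangle-\beta\cdot\dot{\mathsf R}\beta .$$
By (9), $\mathcal O=\mathcal L_1\eta+\mathcal L_2(\eta\otimes\eta)$, where $\mathcal L_1$ and $\mathcal L_2$ are contour integrals and $\mathcal L_2$ is symmetric. By Propositions 1 and 2, it suffices to prove for $g\ge1$ that
$$\dot F_g=\mathcal L_1\omega_{g,1}+\mathcal L_2\Big(\omega_{g-1,2}+\sum_{0<h<g}\omega_{h,1}\omega_{g-h,1}\Big). \tag{18}$$
Throughout this proof $\omega_{0,2}$ means $\mathsf C$.

We have $\partial_s\mathbb E\,\mathsf y=\mathbb E\,\dot{\mathsf y}+\hbar^{-2}\operatorname{Cov}(\mathsf y,\mathcal O)$, and $\dot{\mathsf y}$ is holomorphic in the ellipses. Integrate in $s$ and compare the expansions (11). Modulo holomorphic functions of $x$, we find $\dot y=\mathcal L_1\mathsf C$ and
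$$\dot\omega_{g,1}=\mathcal L_1\omega_{g,2}+\mathcal L_2\Big(\omega_{g-1,3}+2\sum_{0\le h<g}\omega_{h,2}\,\omega_{g-h,1}\Big).$$
In the last sum the free variable belongs to $\omega_{h,2}$. Taking odd parts gives $\dot y\,dx=\mathcal L_1\mathsf B$. By the projection property, $\sum_a\operatorname{Res}\dot\Phi\,\omega_{g,1}=\mathcal L_1\omega_{g,1}$.

Let $g\ge2$. The dilaton equation and $\mathcal D\mathsf C=0$ give
$$\partial_s(\mathcal D\omega_{g,1})=(2-2g)\mathcal L_1\omega_{g,1}+\mathcal L_2\Big((2-2g)\omega_{g-1,2}+2\sum_{0<h<g}(1-2h)\,\omega_{h,1}\omega_{g-h,1}\Big).$$
Symmetrising in $h\leftrightarrow g-h$ gives (18).

Let $g=1$. Along (a), $\mathcal L_1=0$ and $\mathcal L_2\mathsf C=-\operatorname{tr}\dot{\mathsf R}\mathsf A^{-1}=\dot F_1$. Along (b), $\mathcal L_2=0$. At an end $p$ of the cut, with $p'$ the other end, $\omega_{1,1}$ has the same polar part as
$$-\frac{\gamma^2\,dx}{2(y-y(p))(x-p)^2(x-p')^2}.$$
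If $y-y(p)\sim y_p\sqrt{x-p}$, then
$$\operatorname*{Res}_p\dot\Phi\,\omega_{1,1}=-\frac{\dot y_p}{24\,y_p}+\frac{\dot p}{8(p'-p)} .$$
The two residues add up to the derivative of $-\frac1{24}\ln|\gamma^3y_py_{p'}|$, which is $F_1$. ∎

### 4.2 The solvable models

It remains to prove Proposition 3 at the end of (b). By the symmetry $(m,W)\mapsto(-m,-W)$ there are two cases. In both, the terms of order $\hbar^{-2}$ agree by Lemma 1(i).

**The Plancherel sum**, $y=\ln z$. The weight is $\prod(\hbar h)^{-2}\,\gamma^{2|\lambda|-1/12}$. By Lemmas 1 and 2 we may sum over all partitions, so
$$\ln Z_{\rm loc}\approx\gamma^2/\hbar^2-\tfrac1{12}\ln\gamma .$$
This agrees with (16). For $g\ge2$, $F_g$ is proportional to $\gamma^{2-2g}$. The proof of Lemma 6 applies to a variation of $\gamma$, and shows that $F_g$ is also independent of $\gamma$. Hence $F_g=0$.

**The discrete Gaussian sum**, $y=c_1(z-1/z)$ with $c_1>0$ small. There are $n=\epsilon/\hbar$ particles. If $u_i$ are their positions relative to the centre of the cut, the weight is
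$$(\hbar/2\pi)^n\prod_{i<k}(u_i-u_k)^2\prod_ie^{-nu_i^2/2\gamma^2}.$$
As in [GM], we compare the sum with the integral. Let $\psi_0,\dots,\psi_{n-1}$ be the orthonormal Hermite functions of $\xi=\sqrt n\,u/\gamma$. By the Cauchy–Binet formula, the ratio of sum to integral is the determinant of the Riemann sums of $\psi_k\psi_l$, with mesh $2c_1/\sqrt n$.

Mehler's formula gives $|\psi_k(\xi)|\le C^ne^{-c\xi^2}$. Hermite functions are their own Fourier transforms up to scaling, so the transform of $\psi_k\psi_l$ obeys a bound of the same form. Enlarge $I$ by Lemma 1(ii). For $c_1$ small, Poisson summation shows that each Riemann sum is $\delta_{kl}+O(e^{-n})$. The Gaussian integral then gives
$$\ln Z_{\rm loc}\approx\Gamma_0(\epsilon)+\frac{n^2}2\ln\frac{\gamma^2}\epsilon\approx\frac{F_0}{\hbar^2}+\zeta_\hbar-\frac{\ln\epsilon}{12}+\sum_{2\le g\le a/\hbar}\frac{B_{2g}}{2g(2g-2)}\Big(\frac\hbar\epsilon\Big)^{2g-2}.$$
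Formula (16) gives $F_1=-\frac1{12}\ln\epsilon$. For this curve, $y\,dx=\frac\epsilon2(z-1/z)\,d(z+1/z)$, it is known that $F_g=\frac{B_{2g}}{2g(2g-2)}\epsilon^{2-2g}$ for $g\ge2$ [IKT]. This proves Proposition 3. ∎

### 4.3 Summary: proof of Theorem 1

By Lemmas 1–3, we may restrict $Z$ to partitions which agree with $\bar\rho$ outside $I$ and have $|\epsilon-\epsilon^*|<\delta$. The relative error is $O(e^{-c/\hbar})$. For each $\epsilon$, equation (7) gives a local sum. It is regular by Lemma 4, uniformly in $\epsilon$ and small $\hbar$. Apply Proposition 3 and use $r_0+\sum e_j^2=r$. All terms are positive, so the relative error is preserved by the sum over $\epsilon$. ∎

Since $|F_g|\le C^g(2g)!$, one may also stop at any fixed genus $G\ge1$, with relative error $O(\hbar^{2G})$. The bound on $\mathcal Q$ shows that $\epsilon^*$ is a non-degenerate maximum of $F_0$. Without active walls, Taylor expansion at $\epsilon^*$ turns (3) into
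$$Z\sim e^{(r-1)\zeta_\hbar+\kappa_\hbar+\sum_g\hbar^{2g-2}F_g(\epsilon^*)}\Big(\Theta_0+\hbar\big(F_1'\cdot\Theta_1+\tfrac16F_0'''\cdot\Theta_3\big)+\dots\Big).$$
Here $\Theta_k=\sum_\xi\xi^{\otimes k}e^{\frac12F_0''(\xi,\xi)}$, summed over $\xi\in\mathbb Z^r-\epsilon^*/\hbar$ with $\sum\xi_j=0$. These are a theta function and its derivatives.

## 5 Phase transitions: proof of Theorem 2

We vary the mass, an idea of Kuijlaars and McLaughlin [KM]. Colombo and Figalli [CF] used it to prove almost-everywhere regularity for constrained measures with the logarithmic kernel. We need both kernels, and analyticity gives a countable exceptional set.

**Closedness.** The functions $\varphi$ and $(x-\tau_-)(x-\tau_+)P$ depend continuously on the parameters. So a limit of singular points is singular.

**Monotonicity.** Translating by $\alpha$ amounts to keeping $U$ and the walls, and imposing $\int(\rho-1_{x<0})=\alpha$. For $\alpha<\alpha'$,
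$$h=\varphi_\alpha-\varphi_{\alpha'}=2\int\ln|\chi(x-u)|\,(\bar\rho_{\alpha'}-\bar\rho_\alpha)(u)\,du+\text{const}.$$
This extends continuously to $\mathbb C$, or to $\mathbb C/2\pi i\mathbb Z$, and tends to $+\infty$ at infinity. By (1), $\bar\rho_\alpha\ge\bar\rho_{\alpha'}$ where $h<0$. So $h$ is superharmonic on the bounded open set $\{h<0\}$, which must therefore be empty.

Thus $h$ is positive and harmonic for $0<\operatorname{Im}x<\pi$. Its vertical derivative is $-2\operatorname{Im}(y_\alpha-y_{\alpha'})$. Hopf's lemma gives:

$(*)$ *For $\alpha\neq\alpha'$, there is no real point at which $h$ vanishes and $\operatorname{Im}(y_\alpha-y_{\alpha'})$ tends to $0$.*

**Singular walls.** Suppose $\varphi_\alpha(\tau_-)=0$. If $P$ had a pole at $\tau_-$, then on its right we would have $\bar\rho=0$ and $\varphi'\to-\infty$, contradicting (1). So $y_\alpha$ is continuous at $\tau_-$, with imaginary part $\pi$. By $(*)$ this happens for at most one $\alpha$. The wall $\tau_+$ is symmetric.

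**Interior singular points.** For $k\ge2$, let $E_k$ be the set of pairs $(\alpha,x_0)$ such that $\varphi_\alpha(x_0)=0$ and $P_\alpha^2-1$ vanishes at $x_0$ to order exactly $k$. Near such a point,
$$y_\alpha(x)-y_\alpha(x_0)=(x-x_0)^{k/2}G(x),$$
with $G$ holomorphic and $G(x_0)\ne0$. We show that $E_k$ is discrete, hence countable.

Suppose that other points $(\alpha_n,x_n)\in E_k$ converge to $(\alpha,x_0)\in E_k$. By Hurwitz's theorem, $x_n$ is the only zero of $P_{\alpha_n}^2-1$ near $x_0$. So for large $n$ we have $\alpha_n\ne\alpha$ and $y_{\alpha_n}(x_n)=y_\alpha(x_0)$, and the corresponding $G_n$ tend to $G$. By $(*)$, $x_n\ne x_0$.

Put $x=x_0+|x_n-x_0|\,\xi$ and divide $\varphi_\alpha-\varphi_{\alpha_n}$ by $|x_n-x_0|^{k/2+1}$. Along a subsequence, the limit shows that
$$\operatorname{Re}\Big(G(x_0)\big(\xi^{k/2+1}-(\xi\mp1)^{k/2+1}\big)\Big)$$
does not change sign in the upper half-plane. Letting $\xi\to\infty$, neither does $\operatorname{Re}(G(x_0)\xi^{k/2})$. This is impossible for $k\ge3$. For $k=2$, $G(x_0)$ is real, because $\operatorname{Im}y=\pi\bar\rho$ has an extremum at $x_0$. So it is impossible then too.

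**Measure zero.** Each orbit of the translation flow contains at most countably many non-regular points. The flow has no fixed point unless $d=1$ and both walls are infinite, so Fubini's theorem applies. In the excluded case all translates coincide, so all are regular. ∎

## 6 Some applications

### 6.1 Longest increasing subsequence

Take $\chi(x)=x$, $U=0$, $M=\infty$ and $N=T\sqrt q$. Then $e^{-q}Z$ is the probability that a Poisson process of intensity $q$ in the unit square has no increasing chain of $N+1$ points.

- For $T>2$, Theorem 1 reads $e^{-q}Z=1+O(e^{-c\sqrt q})$. A chain exists if each of $N+1$ equal squares along the diagonal contains a point. So $1-e^{-q}Z\ge e^{-C\sqrt q}$, and the order of the remainder is optimal.
- For $T=2$ the wall is singular. By [BDJ], $e^{-q}Z$ tends to the value at $0$ of the Tracy–Widom distribution function, whereas (3) would give $1$.
- For $T<2$ the wall is active, and $2P=x+b^2/(x+T)$ with $b=1-T/2$. Formula (16) gives $-\frac1{12}\ln T+\frac1{24}\ln b$, and the correction to $U$ contributes $-\frac16\ln b$. So the terms of $\ln Z$ after the leading one are $\zeta'(-1)-\frac1{12}\ln N-\frac18\ln b+O(N^{-2})$. This is the known value for the Gross–Witten–Wadia model, and it checks our constants.

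### 6.2 One cut

For the Plancherel measure with one cut and no active wall, (17) is the curve of [E1], with $u_k=2c_k$ and $u_0=-\ln\gamma$. Theorem 1 then proves Eynard's expansion, remainder included. For the $q$-deformed measure it does so for any number of Casimirs, and it supplies the additional constant $\kappa_\hbar=\hbar^2/2880+\dots$

### 6.3 Discrete log-gases

Consider particles on $\hbar(\mathbb Z+\frac12)$ with weight $\prod_{i<k}(u_i-u_k)^2\prod_ie^{-V(u_i)/\hbar}$, where $V$ is analytic. Up to a constant, this is (4) with $\Gamma=\Gamma_0$, $U'=V$ and $m$ of total mass zero. At fixed filling fractions and without singular points, Section 2.2 reduces it to a regular local sum. Saturated regions are allowed, and one that ends at a wall modifies $W$ as in (6).

Off the real axis, $\hbar\sum_i(x-u_i)^{-1}\approx\frac12V'(x)-\mathsf y(x)$ modulo $i\pi\mathbb Z$. By Proposition 1, all cumulants of the resolvent are therefore given by the ordinary topological recursion. This answers the question of [BGG] for these ensembles ($\theta=1$ in their notation).

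The authors of [BGG] expected a different recursion, on the basis of a computation for the discrete Gaussian ensemble, and our conclusion disagrees with that expectation. At low density it has an independent check. The Poisson summation of Section 4.2 applies equally with a polynomial inserted, and shows that the moments equal those of the GUE up to exponentially small terms.

## 7 Conclusion

Outside a closed null set of parameters, the Plancherel and $q$-Plancherel sums are given by the topological recursion, summed over filling fractions, up to a relative error $e^{-c/\hbar}$. The lattice replaces the quadratic loop equation by an equation for $\cosh S\mathsf y$, but Proposition 1 shows that the asymptotic solution is unchanged.

We have not determined the best constant $c$, nor proved Borel summability. The scaling limits at singular parameters and the case $\beta\ne2$ are also not treated.
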